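\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\NN}{\mathcal{N}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
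\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{prob}[prop]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{The dynamics of $\aut(F_3)$ on limits of redundant representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A. Lubotzky conjectured that for a simple Lie group $G$ the space $\Hom(F_n,G)/G$ splits, up to a null set, into the redundant representations, where $\out(F_n)$ acts ergodically, and the primitive stable ones, where it acts properly discontinuously. We disprove this for $n=3$ and every complex simple Lie group of rank at least two which is not of type $A_{2m}$, for instance $\SL_4(\BC)$ and $\Sp_4(\BC)$. We find open sets in which the redundant representations are dense and yet have arbitrarily small relative measure. Thus the boundary of the redundant set has positive measure, and no domain of discontinuity, however it is defined, is complementary to the redundant set.
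\end{abstract}

\maketitle

\section{A short introduction}

Let $G$ be a connected simple Lie group and let $n\ge 3$. A basis of the free group $F_n$ identifies $\Hom(F_n,G)$ with $G^n$, and the resulting Haar measure is invariant under $\aut(F_n)$. One would like to know the ergodic decomposition of this action, and of the induced action of $\out(F_n)$ on $\chi_n(G)=\Hom(F_n,G)/G$. For compact $G$ there is a single component, by a theorem of Gelander \cite{Ge08}. For noncompact $G$ two opposite kinds of behaviour are known. The first belongs to the following class.

\begin{defn}
We write $\RR_n(G)$ for the set of \emph{redundant} representations, those which map some proper free factor of $F_n$ onto a dense subgroup of $G$.
\end{defn}

Gelander and Minsky \cite{GM} proved that $\RR_n(G)$ is open, and that the action on it is minimal and ergodic. The second kind was discovered by Minsky \cite{Mi} for $G=\mathrm{PSL}_2(\BC)$. His \emph{primitive stable} representations send the axes of all primitive elements to uniform quasi-geodesics. They form a \emph{domain of discontinuity}, that is, an open invariant subset of $\chi_n(G)$ on which $\out(F_n)$ acts properly discontinuously. Lubotzky \cite{Lub} suggested that nothing else occurs. The question is posed for connected simple Lie groups in \cite[Problem 7.1]{GM}, and the formulation below follows the survey \cite[\S 3]{Ge24}.

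\begin{conj}[Lubotzky]\label{conj}
Up to a null set, $\chi_n(G)$ is the union of the redundant part, on which the action is ergodic, and the primitive stable part, on which it is properly discontinuous.
\end{conj}

In higher rank one must first say what primitive stable means, a difficulty raised in \cite{GM}. Definitions modelled on Anosov representations have since been given \cite{GGKW,KK}, and they produce domains of discontinuity. A counterexample for one of them might only show that this definition is too narrow. We show that every definition producing a domain of discontinuity fails.

The reason is a phenomenon of small denominators. Write $F_3=\langle a,b,c\rangle$, and keep the images of $a$ and $b$ fixed. For $w\in\langle a,b\rangle$ the element $wc$ is primitive. The values of $c$ which make it elliptic lie in the closure of the redundant set, and we will see that in higher rank they can be dense in an open subset of $G$. On the other hand $c$ has to be exponentially close to such a value before any harm is done. The redundant set then resembles a union of rapidly shrinking intervals around the rational numbers: it is open and dense, but it has small measure.

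\section{Statement of the main results}

Let $\ell(g)$ be the translation length of $g\in G$ on the symmetric space, and let $|[w]|$ be the cyclically reduced length of $w\in F_3$. We denote by $\LL(G)$ the set of $\rho\in\Hom(F_3,G)$ for which
$$
\inf\{\ell(\rho(w))/|[w]|:\ w\text{ primitive}\}>0 .
$$
A redundant representation maps the primitive elements onto a dense subset of $G$. Hence $\LL(G)$ is disjoint from $\RR_3(G)$.

\begin{thm}\label{main}
Let $G$ be a connected complex simple Lie group of rank at least $2$ which is not of type $A_{2m}$. For every $\varepsilon>0$ there is a nonempty relatively compact open set $U\subset\Hom(F_3,G)$ such that
\begin{enumerate}
\item $\RR_3(G)\cap U$ is dense in $U$;
\item $\vol(\LL(G)\cap U)\ge(1-\varepsilon)\vol(U)$.
\end{enumerate}
In particular the boundary of $\RR_3(G)$ has positive Haar measure.
\end{thm}

\begin{cor}\label{cor1}
For $G$ as above, there is a set of positive measure of representations which are not redundant and whose classes belong to no domain of discontinuity in $\chi_3(G)$. In particular Conjecture \ref{conj} is false for $G$.
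\end{cor}

\begin{proof}
Let $F_3=B*\langle x\rangle$ with $\rho(B)$ dense, and choose distinct $w_n\in B$ with $\rho(w_n)\to1$. The automorphisms which fix $B$ and send $x$ to $w_nx$ are distinct in $\out(F_3)$, and they move $\rho$ to points converging to $\rho$. So a domain of discontinuity contains no redundant class. Being open, it contains no limit of such classes. Thus $\LL(G)\cap U$ is as required.
\end{proof}

In contrast to the theorem of \cite{GM}, topological transitivity and ergodicity part ways once we pass to the closure.

\begin{cor}
For $G$ as above, the action of $\aut(F_3)$ on the interior of the closure of $\RR_3(G)$ has dense orbits but is not ergodic. This open set contains a set of positive measure of representations whose $\out(F_3)$-orbits leave every bounded subset of $\chi_3(G)$.
\end{cor}

\begin{proof}
Redundant orbits are dense in this open set by \cite[Theorem 2.4]{GM}, and it contains $U$. Let $\rho\in\LL(G)$. If $\rho\circ\sigma$ is conjugate into a given compact set, then $|[\sigma(w)]|\le C|[w]|$ for all primitive $w$. By \cite[Lemma 3.4]{Mi} this leaves finitely many outer classes $\sigma$.
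\end{proof}

\begin{rem}
The theorem concerns $n=3$, and says nothing about groups of rank one. We also do not claim that the representations in $\LL(G)\cap U$ violate the naive condition that primitive axes be uniformly quasi-geodesic. What we prove is that the interior of the set defined by this condition misses $U$. Any repair of the conjecture therefore has to give up openness.
\end{rem}

The proof uses several ideas from elsewhere. Whitehead's lemma was brought into this subject in \cite{Mi,GM}. The covering argument of Section \ref{sec:pair} is a blender in the sense of Bonatti and D\'iaz \cite{BD}; see Dujardin \cite{Du} for blenders in holomorphic families. Lemma \ref{aval} is a form of the avalanche principle of Goldstein and Schlag \cite{GS}. Growth of restricted families of matrix products for almost every parameter was studied by Fayad and Krikorian \cite{FK} and by Avila and Roblin \cite{AR}. The closest earlier examples that we know are the unstable quasi-isometric embeddings of \cite[Appendix A]{GGKW} and \cite{CLP}, and the robust non-Anosov ones of \cite{Ts}. The former lie in proper subgroups, hence in null sets, and the latter concern groups which are not free.

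\section{Remarks about products of matrices}\label{sec:prod}

Theorem \ref{main} is insensitive to finite coverings, so we assume that $G$ is simply connected. Fix a maximal compact subgroup $K$ and a maximal torus $D$ such that $D_c=D\cap K$ is a maximal torus of $K$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $\omega_1,\dots,\omega_r$ the fundamental weights. The value of a weight $\beta$ at $d\in D$ is written $d^\beta$. Equip the fundamental representations $V_i$ with $K$-invariant Hermitian norms, and let $\iota$ be the opposition involution, so that $V_i^*=V_{\iota(i)}$.

The Dynkin diagram is a tree, so its vertices split into two nonempty sets $I$ and $J$, neither of which contains an edge. Outside type $A_{2m}$ the involution $\iota$ fixes a vertex, and therefore
$$
\iota(I)=I,\qquad \iota(J)=J .
$$
This is our only use of the restriction on the type.

A \emph{flag} $\xi$ is a Borel subgroup. It fixes one line in $V_i$ and one in $V_i^*$, and we let $x_i(\xi)$ and $\phi_i(\xi)$ be unit vectors on them. Let $\xi^+,\xi^-$ be the standard flag and its opposite. For a Cartan decomposition $g=k\exp(H)k'$ put
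$$
\gamma_i(g)=\alpha_i(H),\qquad \xi^+(g)=k\xi^+,\qquad \xi^-(g)=k'^{-1}\xi^- .
$$
Passing to $g^{-1}$ exchanges the two flags and replaces $\gamma_i$ by $\gamma_{\iota(i)}$. The operator norm of $g$ on $V_i$ is $\|g\|_i=e^{\omega_i(H)}\ge e^{\gamma_i(g)/2}$, and $\gamma_i(g)$ is the logarithmic gap between the first two singular values. Since $G$ is simple, the logarithm of the spectral radius of $g$ on each $V_i$ is comparable to $\ell(g)$.

We omit the index $i$ when it is fixed. For some scalar $\zeta$ of modulus one,
\begin{equation}\label{rank1}
g/\|g\|=\zeta\, x(\xi^+(g))\otimes\phi(\xi^-(g))+E,\qquad \|E\|=e^{-\gamma(g)} .
\end{equation}
Hence, if $\gamma(g),\gamma(g')\ge\Delta$ and $t\in G$,
\begin{equation}\label{junction}
\left|\frac{\|gtg'\|}{\|g\|\|t\|\|g'\|}-\frac{|\phi(\xi^-(g))(t\,x(\xi^+(g')))|}{\|t\|}\right|\le 2e^{-\Delta}.
\end{equation}
As $\|\Lambda^2g\|=\|g\|^2e^{-\gamma(g)}$ is submultiplicative,
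\begin{equation}\label{gap}
\|g_1\cdots g_m\|\ge\delta\prod_j\|g_j\|\ \Longrightarrow\ \gamma(g_1\cdots g_m)\ge\sum_j\gamma(g_j)-2\log(1/\delta).
\end{equation}

\begin{lem}\label{aval}
Let $h_1,t_1,\dots,h_m,t_m\in G$, with indices modulo $m$, and let $\delta\ge4e^{-\Delta/2}$. Suppose that for all $j$
$$
\gamma(h_j)\ge\Delta,\qquad \|h_jt_jh_{j+1}\|\ge\delta\|h_j\|\|t_j\|\|h_{j+1}\| .
$$
Then $h_1t_1\cdots h_mt_m$ has spectral radius at least $\prod_j\frac\delta2\|h_j\|\|t_j\|$.
\end{lem}

\begin{proof}
Rescale all the operators to have norm one. Write $h_j=y_j\otimes\psi_j+E_j$ as in \eqref{rank1}, so that $\|E_j\|\le\delta^2/16$. Note that $\delta\le 1$. By \eqref{junction}, $|\psi_j(t_jy_{j+1})|\ge7\delta/8$. Let $X_j$ be the ball of radius $\delta/4$ about $y_j$. For $y\in X_{j+1}$ we get $|\psi_j(t_jy)|\ge\delta/2$ and $\|E_jt_jy\|\le\delta^2/8$. So $h_jt_jy$ is a multiple of a point of $X_j$ by a scalar of modulus at least $\delta/2$. Now go around the cycle repeatedly.
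\end{proof}

The next lemma is a standard consequence of \cite[Proposition 3.4]{KM}, applied in finitely many charts.

\begin{lem}\label{sublevel}
Let $\mathcal P$ be a finite-dimensional space of real analytic functions on a compact connected Lie group. There are $C,\kappa>0$ such that for $f\in\mathcal P$ and $\delta>0$, the Haar probability that $|f|<\delta\max|f|$ is at most $C\delta^\kappa$.
\end{lem}

In particular a product of two or three functions from $\mathcal P$, each with maximum modulus $1$, has maximum modulus bounded away from $0$. We will use the lemma only for matrix coefficients of bounded degree on $K\times K$ and $K\times D_c$. So $\kappa$ can be fixed once and for all, in terms of $G$.

The following estimate treats all the powers of an element at once.

\begin{lem}\label{powers}
There is $\nu>0$, depending only on $G$, such that the following holds for all large $\Delta$, every $i$ and every flag $\xi$. The set of $g\in G$ with $\max_j\|g\|_j\le e^{\nu\Delta}$, and with
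\begin{equation}\label{badpower}
|\phi_i(\xi)(g^mx_i(\xi))|<e^{-\Delta/20}\|g^m\|_i
\end{equation}
for some $m\ne0$, has Haar measure at most $e^{-\nu\Delta}$.
\end{lem}

\begin{proof}
Put $Q=e^{\nu\Delta}$. The constants $C,C_1$ below depend only on $G$. The norm condition and the Haar measure are invariant under inversion, so at the cost of a factor $2$ we consider only $m\ge1$.

Let $N$ be the unipotent radical of $\xi^+$. By the Weyl integration formula, the Haar measure is a multiple of the image of $\prod_\beta|1-d^\beta|^2\,dk\,dn\,dd$ under
$$
(k,n,d)\mapsto g=k\,n\,d\,n^{-1}k^{-1},
$$
where $k\in K$, $n\in N$, and $d\in D$ has $|d^{\alpha_l}|>1$ for all $l$. For fixed $d$, the map $n\mapsto n'=d^{-1}ndn^{-1}$ is a bijection of $N$ with Jacobian $\prod_{\beta>0}|1-d^{-\beta}|^2$. Its inverse is polynomial in $n'$, $d^{\pm\beta}$ and $(1-d^{-\beta})^{-1}$.

Since $g$ is $K$-conjugate to $dn'$, the norm condition bounds $d$ and $n'$ by $Q^C$. So those of our $g$ which have $\log|d^{\alpha_l}|\le s$ for some $l$ have measure at most $Q^{C_1}s$. Take $s=Q^{-C_1-2}$ and discard them. For the others $n^{\pm1}$ is bounded by $Q^C$. Write $d=|d|\theta$ with $\theta\in D_c$. The density, and the measure of the set of relevant pairs $(n,|d|)$, are then at most $Q^C$.

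Fix $n$ and $|d|$, and let $(k,\theta)$ be uniformly random. Put $\lambda=|d|^{\omega_i}$, so that $\|g^m\|\le Q^C\lambda^m$. Let $\Pi$ be the top spectral projection of $ndn^{-1}$ on $V_i$. It is a multiple of $x(n\xi^+)\otimes\phi(n\xi^-)$ by a scalar of modulus at least $1$. By the remark after Lemma \ref{sublevel}, the maximum modulus of
$$
f_0(k)=\phi(\xi)(k\Pi k^{-1}x(\xi))
$$
is bounded below. Now $f_0$ is a Fourier coefficient, with respect to $\theta$, of
$$
f_m(k,\theta)=\lambda^{-m}\phi(\xi)\big(k\,n\,|d|^m\theta\,n^{-1}k^{-1}x(\xi)\big).
$$
So $\max|f_m|$ is bounded below uniformly in $m$. Inequality \eqref{badpower} implies $|f_m(k,\theta^m)|<Q^Ce^{-\Delta/20}$, and $\theta^m$ is again uniformly distributed. By Lemma \ref{sublevel} this event has probability at most $Q^Ce^{-\kappa\Delta/20}$.

For $m\ge\Delta/s$ we have $|f_m|\ge|f_0|-Q^Ce^{-\Delta}$. So all these values of $m$ are covered by the single event $|f_0|<2Q^Ce^{-\Delta/20}$, whose probability obeys the same bound. The total measure is at most $2(Q^{-2}+Q^C\Delta e^{-\kappa\Delta/20})$. This is less than $Q^{-1}$ if $\nu$ is small and $\Delta$ is large.
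\end{proof}

\section{The first two generators}\label{sec:pair}

Let $A=\langle a,b\rangle$, so that $F_3=A*\langle c\rangle$. We identify a representation with a triple $(a,b,c)\in G^3$, and use the same letter for a word and its image. For a reduced word $w$ let $|w|$ be its length, and let $|w|_a,|w|_b$ count the letters $a^{\pm1},b^{\pm1}$ in it. Put
$$
\CC_R=\{c\in G:\ R<\gamma_i(c)<R+1\text{ for all }i\}.
$$
For an open set $O$ of pairs of flags, let $\CC_R(O)$ be the set of $c\in\CC_R$ with $(\xi^+(c),\xi^-(c))\in O$. It is open, and its relative measure in $\CC_R$ does not depend on $R$.

\begin{prop}\label{pair}
There is $C_0$, depending only on $G$, such that for every sufficiently large $T$ there are a nonempty relatively compact open set $\UU\subset G^2$, a nonempty open set $O$ of pairs of flags, and $R_0>0$, with the following properties for each $(a,b)\in\UU$.
\begin{enumerate}
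\item The norms of $a^{\pm1},b^{\pm1}$ on every $V_i$ are at most $e^{C_0T}$.
\item There are $0<\epsilon<1$ and $C>0$ such that $\gamma_i(w)\ge L_i(w)-C$ for all $i$ and $w\in A$, where
$$
L_i(w)=\begin{cases}\frac T2|w|_b+\epsilon|w|,& i\in I,\\[2pt] \frac T2|w|_a+\epsilon|w|,& i\in J.\end{cases}
$$
Moreover, whenever the product $vw$ of two words in $A$ is reduced,
\begin{equation}\label{mult}
\|vw\|_i\ge C^{-1}\|v\|_i\|w\|_i .
\end{equation}
\item If $R\ge R_0$ and $c\in\CC_R(O)$, there are flags $\xi,\xi'$ and words $w_n\in A$ such that, for every $i$, we have $\|w_n\|_i\to\infty$, the operators $w_n/\|w_n\|_i$ converge to a nonzero multiple of $x_i(\xi)\otimes\phi_i(\xi')$, and
$$
\phi_i(\xi')(c\,x_i(\xi))=0 .
$$
\end{enumerate}
\end{prop}

Thus $a$ will have a tiny gap at the roots of $I$ and a huge one at the roots of $J$, and $b$ the other way around. The proof occupies the rest of the section.

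\subsection*{A special flag}
For $i\in I$ let $W_i\subset V_i$ be the plane spanned by the weight spaces of $\omega_i$ and $\omega_i-\alpha_i$. Give $\BP(W_i)$ an affine coordinate $p$ which is $0$ and $\infty$ on these two lines, respectively. For $j\in J$ let $W_j$ be the highest weight line. In both cases let $\pi_i:V_i\to W_i$ be the projection along the other weight spaces. As $I$ contains no edge, each of the other weights is obtained from $\omega_i$ by subtracting simple roots of which at least one is in $J$.

We claim that there is a flag $\xi_0$ such that
\begin{itemize}
\item for $i\in I$, the vector $\pi_ix_i(\xi_0)$ represents the point $p=1/2$, and $W_i\cap\ker\phi_i(\xi_0)$ is the point $p=1$;
\item for $j\in J$, $\phi_j(\xi_0)(\pi_jx_j(\xi_0))\ne0$.
\end{itemize}
Let $f$ be the lowering operator of the principal $\mathfrak{sl}_2$, and try $\exp(f)\xi^+$. Let $v\in V_i$ be a highest weight vector and let $f^qv$ be a lowest one. Here $q\ge2$, since $r\ge2$. Up to scalars, $x=\exp(f)v$ and $\phi=\phi(\xi^+)\circ\exp(-f)$. Hence $\phi(v)\ne0$ and $\phi(fv)=-q\phi(v)$. This gives the second condition. For $i\in I$ it gives $\phi(\pi_ix)=\phi(v+fv)\ne0$, so the two points in the first condition are defined and distinct.

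The commuting subgroups $\SL_2(\BC)$ attached to the roots of $I$ commute with all the projections. They act factor by factor on $\prod_{i\in I}\BP(W_i)$, and trivially on $W_j$ for $j\in J$. So they move the two points to $1/2$ and $1$ without affecting the second condition.

\subsection*{Growth}
Choose $d\in D$ with $d^{\alpha_j}=e^T$ for $j\in J$ and $d^{-\alpha_i}=\theta_i$ for $i\in I$, where $(\theta_i)$ generates a dense subgroup of $(S^1)^I$. This is a regular element. Choose $k\in K$ with $k\xi_0=\xi^+$, put $a_0=kdk^{-1}$, and transport $W_i$, $\pi_i$ and $p$ by $k$. For $m\ge1$,
\begin{equation}\label{apower}
d^{-m\omega_i}a_0^m=\begin{cases}\diag(1,\theta_i^m)\,\pi_i+O(e^{-mT}),& i\in I,\\ \pi_i+O(e^{-mT}),& i\in J.\end{cases}
\end{equation}
We have $|1-\zeta/2|\ge1/2$ for $|\zeta|\le1$. Hence there is $\delta>0$, depending only on $G$, such that for large $T$ the element $a=a_0$ satisfies
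\begin{equation}\label{transv}
|\phi_i(\xi^+)(a^mx_i(\xi^+))|\ge2\delta\|a^m\|_i\qquad\text{for all }i\text{ and }m\ne0 .
\end{equation}
The case $m<0$ is the case $-m$ for $\iota(i)$.

The same computation gives \eqref{transv} for $a=k'd'k'^{-1}$, whenever $k'\in G$ is close to $k$, $d'$ is close to $d$, and $|d'^{\alpha_i}|>1$ for $i\in I$. These elements $a$ form an open set with $a_0$ in its closure. Each of them satisfies, for some $\epsilon\in(0,1)$,
$$
\gamma_i(a^m)\ge\epsilon|m|-1\quad(i\in I),\qquad\gamma_j(a^m)\ge(T-1)|m|-1\quad(j\in J).
$$

Exchanging $I$ with $J$ and $\xi^+$ with $\xi^-$, we obtain in the same way an element $\hat b_0$ and an open set of elements $\hat b$. Let $\tau=\exp(H)$, where $\alpha_i(H)=T$ for all $i$, and put
$$
b_0=\tau\hat b_0\tau^{-1},\qquad b=\tau\hat b\tau^{-1}.
$$
We get an open set $\UU'$ of pairs $(a,b)$ which accumulates at $(a_0,b_0)$ and satisfies (1). The construction is symmetric in $a$ and $b$, up to conjugation by $\tau$.

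To prove (2) on $\UU'$, we may add two letters to $w$ and assume that
$$
w=a^{m_1}\,\tau\,\hat b^{l_1}\,\tau^{-1}\cdots a^{m_q}\,\tau\,\hat b^{l_q}\,\tau^{-1}
$$
with nonzero exponents. By \eqref{junction} and \eqref{transv}, Lemma \ref{aval} applies to a cyclic permutation of this product, with $h_j=\tau^{\pm1}$ and $\Delta=T$. The norm dominates the spectral radius, so \eqref{gap} gives
$$
\gamma_i(w)\ge\sum_{s=1}^q\big(\gamma_i(a^{m_s})+\gamma_i(\hat b^{l_s})+2T-4\log(2/\delta)\big)\ge L_i(w)
$$
for large $T$. In particular all the gaps grow linearly along reduced words. By \cite[Lemma 2.5]{BPS}, linear growth of a gap implies that for long words $v,w$ with $vw$ reduced, the attracting direction of $w$ makes a definite angle with the repelling hyperplane of $v$. With \eqref{junction} this gives \eqref{mult}.

\subsection*{Blenders}
We measure distances in $\BP(V_i)$ by $\|y\wedge y'\|/(\|y\|\|y'\|)$, which is at most $1$. For a compact set $X\subset\BP(V_i)$ put
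$$
\Lip(g,X)=\|\Lambda^2g\|\max_{y\in X}(\|y\|/\|gy\|)^2 .
$$
This bounds the Lipschitz constant of $g$ on $X$, is continuous in $g$, and is submultiplicative along compositions.

\begin{lem}\label{blender}
Let $T$ be large and $(a,b)=(a_0,b_0)$. For $i\in I$ there are disjoint compact sets $\SSS_i,\BB_i\subset\BP(V_i)$, with $\inte\BB_i\neq\emptyset$, and a point $o_i\in\BP(V_i)$, such that:
\begin{enumerate}
\item[(a)] $ba^m\BB_i\subset\inte\BB_i$ for all $m\ge1$;
\item[(b)] $\sup_{m\ge1}\Lip(ba^m,\SSS_i)<\infty$;
\item[(c)] for every $(y_i)\in\prod_{i\in I}\SSS_i$ there are arbitrarily large $m$ such that $ba^my_i\in\inte\SSS_i$ for all $i\in I$;
\item[(d)] some flag $\xi$ has $x_i(\xi)\in\inte\SSS_i$ for all $i\in I$;
\item[(e)] if $\KK_i$ is a small enough closed ball about $o_i$, then $b^{-l}a^{-1}\KK_i\subset\inte\KK_i$ for large $l$, and $\Lip(b^{-l}a^{-1},\KK_i)\to0$ as $l\to\infty$.
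\end{enumerate}
The same holds for $J$, with $a$ and $b$ exchanged.
\end{lem}

\begin{proof}
Write $x=x_i(\xi^+)$ and $\phi=\phi_i(\xi^+)$. By \eqref{rank1} for $\tau^{\pm1}$, and the analogue of \eqref{transv} for $\hat b_0$, we have in every $V_i$
\begin{equation}\label{bpower}
b^l/\|b^l\|=\zeta_l\,x\otimes\phi+O(e^{-T}),\qquad|\zeta_l|=1,
\end{equation}
uniformly in $l\ne0$.

Fix $i\in I$, and for $y\notin\ker\pi_i$ write $p(y)$ for $p(\pi_iy)$. Let $\BB_i$ be a closed ball about $x$, independent of $T$, on which $|p|<2/3$ and $|\phi(a^my)|\ge\delta\|a^m\|\|y\|$ for all $m\ge 1$. Then (a) follows from \eqref{bpower}.

The element $b^{-1}$ is proximal on $V_i$; let $o_i$ be its attracting point. By \eqref{bpower} this point is close to $x$, and the repelling hyperplane is close to $\ker\phi$. By \eqref{transv} that hyperplane does not contain $a^{-1}o_i$. This gives (e).

Next, the map $\pi_ib|_{W_i}$ is invertible. Indeed $\Lambda^2W_i$ is a highest weight line in $\Lambda^2V_i$, of weight $2\omega_i-\alpha_i=\sum_{j\in J}n_j\omega_j$ with $n_j\ge0$. So the determinant of this map is $\prod_j(\pi_jb|_{W_j})^{n_j}$. The factors are nonzero by \eqref{bpower} and the second property of $\xi_0$.

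Let $\mu$ be the induced M\"obius transformation of $\BP(W_i)$. By \eqref{bpower} its matrix is close to one of rank one, with image $p=1/2$ and kernel $p=1$. So the pole of $\mu$ is close to $1$, and $\mu$ is close to $1/2$ near $-1$. Let $\varrho$ be the modulus of the pole. The circle $|p|=\varrho$ contains a point where $|\mu|>\varrho$ and a point where $|\mu|<\varrho$. So does every circle $|p|=\varrho'$ with $|\varrho'-\varrho|\le s$, for some $0<s<1/10$. Each of these circles therefore contains a point where $|\mu|=\varrho$. Put
$$
\SSS_i=\big\{y:\ \|y\|\le C\|\pi_iy\|,\ \ \big||p(y)|-\varrho\big|\le s\big\},
$$
with $C$ so large that the first inequality is strict on $b\,\BP(W_i)$. This set is disjoint from $\BB_i$, and (b) follows from \eqref{apower}.

Given $y_i\in\SSS_i$, choose $\zeta_i\in S^1$ with $|\mu(\zeta_ip(y_i))|=\varrho$. Let $m\to\infty$ so that $\theta_i^m\to\zeta_i$ for all $i\in I$. By \eqref{apower}, $ba^my_i$ converges to a point of $\inte\SSS_i$. This is (c). Finally, any tuple of points in $\prod_{i\in I}\BP(W_i)$ comes from a single flag $\xi'$. Choosing them with $|\mu|=\varrho$, we get (d) with $\xi=b\xi'$.
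\end{proof}

\subsection*{Resonance}
We now prove (3). Let $\Lambda$ be strictly larger than all the suprema in (b), for $I$ and for $J$. By (d) there are flags $\xi_1,\xi_2$ with
$$
x_i(\xi_1)\in\inte\SSS_i\quad(i\in I),\qquad x_j(\xi_2)\in\inte\SSS_j\quad(j\in J).
$$
Perturbing them, we may assume that $\phi_i(\xi_2)(o_i)\ne0$ and $\phi_j(\xi_1)(o_j)\ne0$. Choose balls $\KK_i,\KK_j$ as in (e) on which these functionals do not vanish. Let $O$ be a neighborhood of $(\xi_1,\xi_2)$ on whose closure all these conditions still hold.

By Lemma \ref{blender} and compactness there are a finite set $\NN$ of large integers and $\eta>0$ with the following properties, for all $i\in I$ and $m\in\NN$:
\begin{itemize}
\item $ba^m\BB_i\subset\BB_i$ and $\Lip(ba^m,\SSS_i)\le\Lambda$;
\item $b^{-m}a^{-1}\KK_i\subset\KK_i$ and $\Lip(b^{-m}a^{-1},\KK_i)\le1/\Lambda$;
\item given sets $X_i\subset\SSS_i$ $(i\in I)$ of diameter at most $\eta$, some $m\in\NN$ satisfies $ba^mX_i\subset\SSS_i$ for all $i\in I$.
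\end{itemize}
We require the symmetric properties for $J$ as well. All of them come from finitely many strict conditions, so they hold on a bounded neighborhood of $(a_0,b_0)$. Let $\UU$ be its intersection with $\UU'$, and let $(a,b)\in\UU$.

Call $g\in G$ \emph{admissible} if for all $i\in I$ and $j\in J$
$$
g\KK_i\subset\SSS_i,\quad\Lip(g,\KK_i)\le\eta,\qquad g^{-1}\KK_j\subset\SSS_j,\quad\Lip(g^{-1},\KK_j)\le\eta .
$$
By \eqref{rank1}, every $c\in\CC_R(O)$ is admissible once $R$ is larger than some $R_0$.

If $g$ is admissible, choose $m,l\in\NN$ with $ba^mg\KK_i\subset\SSS_i$ and $ab^lg^{-1}\KK_j\subset\SSS_j$ for all $i\in I$ and $j\in J$. Then $(ba^m)\,g\,(ab^l)^{-1}$ is again admissible, since on each side a factor $\Lambda$ is compensated by a factor $1/\Lambda$. Starting from $c$ we obtain admissible elements $u_ncv_n$, where
$$
u_n=ba^{m_n}\cdots ba^{m_1},\qquad v_n=b^{-l_1}a^{-1}\cdots b^{-l_n}a^{-1}.
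$$
By (2) all the gaps of $u_n$ and $v_n$ tend to infinity. Pass to a subsequence along which their flags converge, and put $\xi=\lim\xi^+(v_n)$ and $\xi'=\lim\xi^-(u_n)$.

Let $i\in I$. The compact sets $v_n\KK_i$ are nested. Since $\KK_i$ lies in no hyperplane, \eqref{rank1} shows that $x_i(\xi)$ belongs to all of them. So $u_nc\,x_i(\xi)\in\SSS_i$ for all $n$. Similarly $u_n\BB_i\subset\BB_i$ shows that $\lim x_i(\xi^+(u_n))\in\BB_i$. If $\phi_i(\xi')(c\,x_i(\xi))$ were nonzero, then $u_nc\,x_i(\xi)$ would converge to this point of $\BB_i$. That is impossible, since $\BB_i\cap\SSS_i=\emptyset$.

The same argument for the inverses gives $\phi_j(\xi)(c^{-1}x_j(\xi'))=0$ for $j\in J$. By duality this is the required equation for $\iota(j)$, and $\iota(J)=J$. Finally, the word $w_n=v_nu_n$ is reduced. By \eqref{mult} and \eqref{rank1}, a subsequence of $w_n/\|w_n\|_i$ converges as stated. This proves Proposition \ref{pair}. \qed

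\section{Density}

In this section we prove the first part of Theorem \ref{main}.

\begin{prop}\label{density}
For $R\ge R_0$, every point of $\UU\times\CC_R(O)$ is a limit of redundant representations.
\end{prop}

\begin{proof}
Let $(a,b,c)$ be such a point, with $\xi,\xi',w_n$ as in Proposition \ref{pair}(3). Fix a regular element $d_0\in D_c$ of infinite order, and consider the holomorphic maps $f_n:G\to\BC^r$ with components
$$
f_{n,i}(g)=\big(\tr_{V_i}(w_ng)-\tr_{V_i}(d_0)\big)/\|w_n\|_i .
$$
They converge locally uniformly to a map $f$ whose $i$-th component is a nonzero multiple of $\phi_i(\xi')(g\,x_i(\xi))$. In particular $f(c)=0$.

The zero set of $f$ has codimension at least $r$. Indeed, after a left and a right translation we may assume that $\xi=\xi^+$ and $\xi'=\xi^-$. The $i$-th component then vanishes on the Bruhat cell $B^-\sigma B^+$ exactly when $\sigma\omega_i\ne\omega_i$. If this holds for all $i$, then every simple reflection occurs in $\sigma$. The codimension of the cell, which is the length of $\sigma$, is then at least $r$.

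So $c$ is an isolated zero of the restriction of $f$ to some $r$-dimensional complex submanifold. Such a zero has positive degree, and hence $f_n$ has zeros $c_n\to c$. The fundamental characters separate semisimple conjugacy classes \cite[\S 6]{St}, and $d_0$ is regular. Therefore $y=w_nc_n$ is conjugate to $d_0$.

Fix $n$. The Lie algebra of the closure of $\langle y\rangle$ contains some $Y\ne0$. There are regular semisimple elements $a'$, arbitrarily close to $a$, with two properties. First, the eigenvalues of $\Ad(a')$ on the root spaces of $a'$, together with their complex conjugates, are pairwise distinct. Second, $Y$ has a nonzero component in each of these root spaces.

By the first property, the root spaces are irreducible over $\mathbb R$ under $\Ad(a')$, and the projection to each of them is a real polynomial in $\Ad(a')$. By the second, the real Lie algebra of the closure of $\langle a',y\rangle$ contains them all. So this group is dense in $G$.

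The elements $a,b,w_nc$ form a basis of $F_3$. The representation sending them to $a',b,y$ is redundant, and it is arbitrarily close to $(a,b,c_n)$.
\end{proof}

\section{Folding}

To prove the second part of Theorem \ref{main} we have to control all primitive elements, and not only those which contain $c$ once. We show that each of them is built from one word in $AcA$ and from words of very low complexity.

Write a reduced word $s\in A$ as
$$
s=a^{m_0}b^{\sigma_1}a^{m_1}\cdots b^{\sigma_q}a^{m_q},\qquad\sigma_j=\pm1,\quad m_j\in\mathbb Z .
$$
We say that $s$ is \emph{thin} if the following two conditions hold, and also hold with $a$ and $b$ exchanged:
\begin{itemize}
\item the sequence $\sigma_1,\dots,\sigma_q$ changes sign at most once;
\item the integers $\sigma_jm_j$, for those $1\le j<q$ with $\sigma_j=\sigma_{j+1}$, differ from one another by at most $1$.
\end{itemize}
Subwords of thin words are thin. Such a word is determined by $q$, its first sign, the place of the sign change, four integers bounded by $|s|$, and at most $q$ binary choices. Hence for every $i$ and $S\ge1$,
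\begin{equation}\label{count}
\#\{s\text{ thin}:\ L_i(s)\le S\}\le CS^6\,2^{2S/T},
\end{equation}
where $C$ depends on $\epsilon$.

\begin{lem}\label{fold}
Let $w\in F_3$ be primitive and not conjugate into $A$. There are $u,v,z\in A$ such that, with $g=ucv$, the element $w$ is conjugate either to $g^{\pm1}$ or to a word
$$
s_1\,z\,g^{m_1}z^{-1}\;s_2\,z\,g^{m_2}z^{-1}\cdots s_q\,z\,g^{m_q}z^{-1}
$$
with $s_j\neq1$ thin and $m_j\ne0$. In both cases the word is cyclically reduced as written. If $z\ne1$ then $g$ is cyclically reduced.
\end{lem}

\begin{proof}
Regard $w$ as a cyclically reduced cyclic word. Its \emph{syllables} are the possibly empty words between consecutive letters $c^{\pm1}$. Each occurrence of $c^{\pm1}$ has a tail and a head, the tail being on the left of $c$ and on the right of $c^{-1}$. The \emph{leg} at a tail or a head is the adjacent syllable, read away from that end. We use three kinds of \emph{folds}, where $y$ is a letter of $A$:
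\begin{enumerate}
\item[(F1)] if all tail legs begin with $y$, take $y^{-1}c$ as the new third generator;
\item[(F2)] if all head legs begin with $y$, take $cy$;
\item[(F3)] if some but not all syllables are empty, and all nonempty legs begin with $y$, take $y^{-1}cy$.
\end{enumerate}
A fold deletes the first letter of each leg concerned, and leaves the word cyclically reduced.

Perform folds as long as possible. Once a syllable is empty it stays empty, and only (F3) can apply. So the folds (F1) and (F2) come first and produce $g=ucv$. The folds (F3) then produce $c'=zgz^{-1}$. If all syllables end up empty then (F3) was never used, and $w$ is conjugate to $g^{\pm1}$ because it is primitive. Otherwise $w$ has the stated form, where the $s_j$ are the final nonempty syllables. If $z\ne1$ then $vu$ was one of the original syllables. It remains to show that the $s_j$ are thin.

The Whitehead graph of a cyclic word has the six letters as vertices, and an edge joining $x^{-1}$ to $y$ for each subword $xy$. For a primitive word it is disconnected or has a cutpoint \cite{Wh}. We deduce, for any basis of $A$:
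\begin{itemize}
\item[$(*)$] if the subwords of the syllables contribute a $4$-cycle on the letters of $A$, then some fold applies.
\end{itemize}
Indeed, the neighbors of $c$ and $c^{-1}$ on the cycle are the first letters of the tail legs and of the head legs, respectively. Both sets are nonempty, and $c$ is joined to $c^{-1}$ exactly when some syllable is empty. If none is empty, one of the two sets must be a single letter, and (F1) or (F2) applies. If one is empty, the two sets must be the same single letter, and (F3) applies. In all other cases the graph is connected and has no cutpoint.

Two sign changes in a final syllable would give subwords $ba^mb^{-1}$ and $b^{-1}a^{m'}b$ with $m,m'\ne0$. These contribute a $4$-cycle, contrary to $(*)$.

Suppose next that $ba^mb$ and $ba^{m'}b$ occur in final syllables or their inverses, with $m<l<m'$. Rewrite $w$ in the basis $(a,f,c')$, where $f=a^lb$. We get subwords $fa^{m-l}f$ and $fa^{m'-l}f$, which contribute a $4$-cycle. Folds with $y=a^{\pm1}$ do not disturb these subwords. So by $(*)$, after finitely many such folds, a fold with $y=f^\sigma$ applies, where $\sigma=\pm1$.

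Translate this back to the basis $(a,b,c')$. If that fold is (F1), then all tail legs begin with the same word $a^jb^\sigma$, and (F1) applies in this basis too. The same goes for (F2). If it is (F3), there are integers $j,j'$ such that the tail legs begin with $a^jb^\sigma$ and the head legs with $a^{j'}b^\sigma$, except in the syllables which have vanished. Those have head leg $a^{j'-j}$ and tail leg $a^{j-j'}$.

If $j=j'$ then (F3) applies. If $j'>j$, then either $j'>0$ and all head legs begin with $a$, or $j<0$ and all tail legs begin with $a^{-1}$. The case $j'<j$ is symmetric. So some fold applies to the final word, which is a contradiction. Exchanging $a$ and $b$ completes the proof.
\end{proof}

\section{Nonergodicity}

\begin{prop}\label{measure}
If $T$ is large enough in terms of $G$, then for every $(a,b)\in\UU$ the proportion of $c\in\CC_R$ with $(a,b,c)\in\LL(G)$ tends to $1$ as $R\to\infty$.
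\end{prop}

This completes the proof of Theorem \ref{main}. By dominated convergence, the proportion of $\LL(G)$ in $U=\UU\times\CC_R(O)$ tends to $1$. By Proposition \ref{density}, $\RR_3(G)$ is dense in $U$.

Fix $(a,b)\in\UU$. From now on constants may depend on this pair unless we say otherwise, $R$ is large, and $c$ is random in $\CC_R$. Call a word \emph{simple} if it is reduced and has the form $t_0c^{\pm1}t_1$ or $t_0c^{\pm1}t_1c^{\pm1}t_2$ with $t_j\in A$. For such a word $w$, let $\|w\|_i^*$ be the product of the norms on $V_i$ of these three or five factors.

\begin{lem}\label{simple}
For every simple word $w$, every $i$ and every $\delta>0$, the probability that $\|w\|_i<\delta\|w\|_i^*$ is at most $C\delta^\kappa$.
\end{lem}

\begin{proof}
Write $c=k\exp(H)k'$ and fix $H$, so that $(k,k')$ is uniform in $K\times K$. It suffices to bound the maximum of $\|w\|/\|w\|^*$ over $K\times K$ from below. We can then apply Lemma \ref{sublevel} to a matrix coefficient of $w$ which attains this maximum.

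By \eqref{rank1}, the ratio $\|w\|/\|w\|^*$ differs by $O(e^{-R})$ from a product of at most three functions of the independent flags $\xi^\pm(c)$. Each has one of the forms
$$
\frac{\|t\,x(\xi)\|}{\|t\|},\qquad\frac{\|\phi(\xi)\circ t\|}{\|t\|},\qquad\frac{|\phi(\xi')(t\,x(\xi))|}{\|t\|}.
$$
By the remark after Lemma \ref{sublevel}, we need only bound the maximum of each of them from below.

That maximum is $1$, except for the middle factor of a word whose two exponents of $c$ are opposite. In this case $\xi'=\xi$ and $t\ne1$. Choose a letter $y$ of $A$ such that $y^{-1}ty$ is reduced. By \eqref{mult}, $\|y^{-m}ty^m\|\ge C^{-2}\|y^{-m}\|\|t\|\|y^m\|$. Taking $\xi=\xi^+(y^m)=\xi^-(y^{-m})$ with $m$ large, we see from \eqref{junction} that the maximum is at least $C^{-2}/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{measure}]
For $u,v,z\in A$ with $g=ucv$ put
$$
S=R+T(|u|+|v|).
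$$
By Proposition \ref{pair}(1), $\max_j\log\|g\|_j\le C_1S$, where $C_1$ depends only on $G$. Fix $M\ge\max(1,5C_1/\nu)$, also depending only on $G$. Call the triple $(u,v,z)$ \emph{short} if $T|z|\le MS$, and \emph{long} otherwise. We first exclude a small set of values of $c$ for each triple.

\subsubsection*{Excluding parameters: short triples}
One of $a,b$ accounts for at least half the letters of $u$ and $v$. So we can choose $i=i(u,v)$ with
$$
L_i(u)+L_i(v)\ge T(|u|+|v|)/4 .
$$
Consider those of the words
$$
g^{\pm1},\qquad g^{\pm2},\qquad g^{\pm1}z^{-1}s\,z\,g^{\pm1},\qquad g^{\pm1}z^{-1}s,\qquad s\,z\,g^{\pm1}
$$
which are reduced as written, where $s$ is thin, $L_i(s)\le S$, and the signs are independent. They are simple. We exclude $c$ unless each of them satisfies
\begin{equation}\label{test}
\|w\|_i\ge e^{-S/100}\|w\|_i^* .
\end{equation}
By \eqref{count}, at most $CS^73^{(M+3)S/T}$ words are tested for a given value of $|u|+|v|$. By Lemma \ref{simple}, each fails with probability at most $Ce^{-\kappa S/100}$. If $T$ is large in terms of $M$ and $\kappa$, the excluded proportion is at most
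$$
C\sum_{q\ge0}(R+Tq)^7e^{-\kappa(R+Tq)/200},
$$
which tends to $0$ as $R\to\infty$.

\subsubsection*{Excluding parameters: long triples}
Put $\Delta=T|z|/5$, choose $i=i(z)$ with $L_i(z)\ge T|z|/4$, and let $\xi=\xi^-(z)$. We exclude $c$ if $g$ satisfies \eqref{badpower} for some $m\ne0$. The map $c\mapsto g$ preserves the Haar measure, and $C_1S\le\nu\Delta$. So by Lemma \ref{powers} the excluded set has measure at most $e^{-\nu T|z|/5}$.

There are at most $8\cdot27^q$ long triples with $|z|=q$, and none unless $q>R/T$. If $T$ is large in terms of $\nu$, the total excluded measure tends to $0$, whereas $\vol(\CC_R)\to\infty$.

\medskip

Now let $c$ be a value which has not been excluded, and let $w$ be primitive. If $w$ is conjugate into $A$, then Proposition \ref{pair}(2), applied to its powers, shows that $\ell(w)$ is at least a fixed multiple of $|[w]|$. Otherwise put $w$ in the form given by Lemma \ref{fold}, with $z=1$ in the first case of that lemma. We will cut this cyclic word as $h_1t_1\cdots h_mt_m$ so that, on the chosen $V_i$ and for some $\Delta\ge R/5$,
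\begin{equation}\label{cut}
\gamma(h_j)\ge\Delta,\qquad\|h_jt_jh_{j+1}\|\ge e^{-\Delta/10}\|h_j\|\|t_j\|\|h_{j+1}\| .
\end{equation}

\subsubsection*{Cutting: short triples}
Put $\Delta=S/5$. By \eqref{test}, \eqref{gap} and Proposition \ref{pair}(2),
$$
\gamma(g^{\pm1})\ge L_i(u)+L_i(v)+R-2C-S/50\ge\Delta .
$$
If one of the thin words $s$ in $w$ has $L_i(s)>S$, write $s=s's_0s''$ with $L_i(s')$ and $L_i(s'')$ between $S/4$ and $S/2$. This is possible because each letter contributes at most $T$ to $L_i$. The words $s',s''$ are thin, and their gaps are at least $S/4-C\ge\Delta$.

Take for the $h_j$ all the occurrences of $g^{\pm1}$ and all these words $s',s''$. Each $t_j$ then lies in $A$, and each product $h_jt_jh_{j+1}$ is either a tested word or a reduced word $s's_0s''$. In the first case \eqref{test} and \eqref{mult} give
$$
\|h_jt_jh_{j+1}\|\ge C^{-2}e^{-S/100}\|h_j\|\|t_j\|\|h_{j+1}\|,
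$$
and in the second case \eqref{mult} alone suffices. So \eqref{cut} holds.

\subsubsection*{Cutting: long triples}
Here $\Delta=T|z|/5$, and $\gamma(z^{\pm1})\ge T|z|/4-C\ge\Delta$. Take for the $h_j$ the displayed occurrences of $z^{\pm1}$. For the products $z^{-1}sz$, \eqref{cut} follows from \eqref{mult}. For the products $zg^mz^{-1}$ it follows from \eqref{junction} and the failure of \eqref{badpower}, since $\xi^-(z)=\xi^+(z^{-1})$.

\subsubsection*{Conclusion}
Apply Lemma \ref{aval} to \eqref{cut}, and recall that $\log\|h_j\|\ge\Delta/2$. The logarithm of the spectral radius of $w$ on $V_i$ is at least
\begin{equation}\label{sum}
\sum_j\Big(\frac\Delta8+\frac14\log\|h_j\|+\log\|t_j\|\Big).
\end{equation}
A piece $t\in A$ has $\log\|t\|\ge(\epsilon|t|-C)/2$, and the constants are absorbed by the terms $\Delta/8$. For a short triple the only other pieces are $g^{\pm1}$, and $|g|\le S=5\Delta$. So in this case \eqref{sum} is at least a fixed multiple of $|[w]|$.

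For a long triple the other pieces are the powers $g^m$. The word $g$ is then cyclically reduced and primitive, and $(u,v,1)$ is a short triple. By the case just treated, $\ell(g)$ is at least a fixed multiple of $|g|$. Hence $\log\|g^m\|$ is at least a fixed multiple of $|g^m|$, and again \eqref{sum} is at least a fixed multiple of $|[w]|$. Therefore $(a,b,c)\in\LL(G)$.
\end{proof}

\section{Some related problems}

\subsection{More generators}
The assumption $n=3$ enters through \eqref{count}. If $A$ has rank at least $3$, its proper free factors are not cyclic, and the words surviving in Lemma \ref{fold} are far more numerous.

\begin{prob}
Does the boundary of $\RR_n(G)$ have positive measure for all $n\ge3$, when $G$ is as in Theorem \ref{main}?
\end{prob}

\subsection{Other groups}
In type $A_{2m}$ the opposition involution exchanges $I$ and $J$. For a split real group, an open set of elements have two eigenvalues of equal modulus on some $V_i$, and the proof of Lemma \ref{powers} breaks down.

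\begin{prob}
Does Theorem \ref{main} hold for every simple Lie group of real rank at least two, and in particular for $\SL_3(\mathbb R)$ and $\SL_3(\BC)$?
\end{prob}

\subsection{What remains of the conjecture}
The nonredundant representations found here have proper orbits, although they lie in no domain of discontinuity. A purely measure-theoretic form of Lubotzky's conjecture may therefore survive.

\begin{prob}
Is the action of $\out(F_n)$ dissipative on the complement of the redundant part of $\chi_n(G)$, for every connected simple Lie group $G$ and every $n\ge3$?
\end{prob}

\end{document}
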